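# Closed Weingarten hypersurfaces with normal-dependent prescribed curvature: estimates and existence for every $\sigma_k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a global curvature estimate for closed admissible hypersurfaces satisfying $f(\kappa)=\psi(x,\nu)$. Here $f$ is any concave elliptic curvature function with $f_i\ge c/(1+|\kappa|)$, and $\psi>0$ is arbitrary. The estimate covers $\sigma_k$ for every $k$, including the range $3\le k<n/2$, which was open even in Euclidean space. The exponent in the condition on $f$ is sharp. As a consequence, we extend the existence theorem of Andrade, Barbosa and de Lira in warped products to right-hand sides that depend on the normal.

## 1. Introduction

Let $n\ge2$, and let $\Gamma\subset\mathbb R^n$ be an open convex symmetric cone containing the positive cone. Throughout, $f\in C^\infty(\Gamma)$ is symmetric and satisfies

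$$f>0,\qquad f_i:=\partial f/\partial\kappa_i>0,\qquad f\text{ is concave},\qquad \sup_\Gamma f=\infty. \tag{F}$$

Let $\Sigma$ be a hypersurface with unit normal $\nu$ in a Riemannian manifold $\bar M^{n+1}$. Its shape operator is $A=\bar\nabla\nu$, with eigenvalues $\kappa_1\ge\dots\ge\kappa_n$. We study

$$f(\kappa(x))=\psi(x,\nu(x)),\qquad \kappa(x)\in\Gamma, \tag{1.1}$$

where $\psi$ is a smooth positive function on the unit tangent bundle $S\bar M$.

### Previous results

For $\psi$ independent of $\nu$, Caffarelli, Nirenberg and Spruck [CNS2] constructed star-shaped solutions in $\mathbb R^{n+1}$. Andrade, Barbosa and de Lira [ABL] extended this to warped products $I\times_hM$. They assume strict barriers, $\partial_t(h\psi)\le0$, and positive lower bounds for $\sum f_i$ and $\sum f_i\kappa_i$.

When $\psi$ depends on $\nu$, the main obstacle is the curvature estimate. Guan, Li and Li [GLL, Remark 3.5] asked whether it holds for $f=\sigma_k^{1/k}$. Apart from the classical cases $k=1,n$, the following was known for closed star-shaped admissible hypersurfaces.

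* In $\mathbb R^{n+1}$ the estimate holds for $k=2$ (Guan–Ren–Wang [GRW]; see [SX] for space forms), and for $k=n-1$ and $k=n-2$ (Ren–Wang [RW1, RW2]).
* In 2026, Yan [Yan] proved it in $\mathbb R^{n+1}$ for $n/2\le k<n$. Independently, Yang [Yang] proved it for $3\le k<n<2k$.
* In warped products, Chen, Li and Wang [CLW] proved the estimate and existence for $k=2$ and $k=n-1$.
* For general $k$, estimates were known under an additional convexity or semiconvexity assumption [GRW, CLW, Lu].
* Some other particular operators have been treated, such as the product of the $p$-fold sums of the $\kappa_i$ for $p\ge n/2$ [D].
* The estimate fails for the quotients $\sigma_k/\sigma_l$, $1\le l<k$ [GRW].

### New results

We use one structure condition:

$$\inf\big\{(1+|\kappa|)f_i(\kappa):\ 1\le i\le n,\ a_1\le f(\kappa)\le a_2\big\}>0\qquad\text{for all }0<a_1<a_2. \tag{E}$$

**Theorem A (curvature estimate).** *Let $\Omega\subset\bar M$ be compact. Let $V$ be a smooth vector field, and let $\Phi$ be a smooth function with $\bar\nabla^2\Phi>0$ on $\Omega$. Assume (F), and assume either that (E) holds or that $\psi$ is independent of $\nu$. Let $\Sigma\subset\Omega$ be a smooth closed solution of (1.1) with $\langle V,\nu\rangle\ge\tau_0>0$. Then*

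$$\max_\Sigma|A|\le C,$$

*where $C$ depends only on $\bar M,\Omega,V,\Phi,f,\tau_0$, a positive lower bound for $\psi$, and an upper bound for $\|\psi\|_{C^2}$.*

Completeness is not needed, so $\bar M$ may be replaced by any neighbourhood of $\Omega$.

**Theorem B (existence).** *Let $M^n$ be a closed connected Riemannian manifold, and let $\bar M=I\times M$ carry the metric $dt^2+h(t)^2g_M$. Suppose $h'>0$ on $[t_-,t_+]\subset I$, and put $f_0(t)=f(h'/h,\dots,h'/h)$. Assume (F), and assume either that (E) holds or that $\psi$ is independent of $\nu$. Suppose that, over $[t_-,t_+]\times M$:*

1. *$\limsup_{\kappa\to\xi}f(\kappa)\le\bar\psi_0$ for all $\xi\in\partial\Gamma$, for some constant $\bar\psi_0<\min\psi$;*
2. *$\psi(\cdot,\partial_t)\ge f_0(t_-)$ on $\{t=t_-\}$, and $\psi(\cdot,\partial_t)\le f_0(t_+)$ on $\{t=t_+\}$;*
3. *$\partial_t(h\psi)\le0$ at all unit vectors $\nu\perp\partial_t$, where $\nu$ is kept parallel along the $t$-lines.*

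*Then there is a smooth $u:M\to[t_-,t_+]$ whose graph, oriented by $\langle\nu,\partial_t\rangle>0$, solves (1.1). If the inequalities in 2 are strict, then $t_-<u<t_+$.*

Theorem B contains the main theorem of [ABL], whose lower bound on $\sum f_i$ forces $\sup f=\infty$. It also removes their hypothesis on $\sum f_i\kappa_i$.

**Corollary C.** *Theorems A and B hold, with $\psi$ depending on $\nu$, for:*

* *$f=\sigma_k^{1/k}$ on the Gårding cone $\Gamma_k$, for every $1\le k\le n$;*
* *$f=P^{1/d}$, for every symmetric homogeneous hyperbolic polynomial $P$ of degree $d$ whose Gårding cone contains the positive cone, for example $\prod_{i_1<\dots<i_p}(\kappa_{i_1}+\dots+\kappa_{i_p})$ for every $p$;*
* *$f=(\sigma_k/\sigma_l^{\alpha})^{1/(k-\alpha l)}$ on $\Gamma_k$, for $1\le l<k\le n$ and $0\le\alpha<1$.*

Taking $V=X$ and $\Phi=|X|^2/2$ in $\mathbb R^{n+1}$ answers the question of Guan, Li and Li for closed star-shaped hypersurfaces and all $k$. In Section 8 we show that Theorem A becomes false if $1+|\kappa|$ in (E) is replaced by $(1+|\kappa|)^{1+\varepsilon}$, for any $\varepsilon>0$.

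We do not treat hypersurfaces with boundary. The constant in Theorem A is not explicit, because one step uses compactness.

### Method

We use no special concavity inequality for $\sigma_k$. The proof has three steps.

1. We replace $\kappa_1$ by the curvature $\mu$ of the largest inscribed tangent ball. This removes the bad third-order term, except where $\kappa_n<-\mu/2$ (Section 3). The function $\mu$ and the reflection used to differentiate it come from the noncollapsing estimates of Andrews [A], Andrews–Langford–McCoy [ALM] and Brendle [B].
2. We show that every blow-up limit is convex, using Korevaar's gradient estimate method [K] (Section 4).
3. From this weak convexity we build a uniformly small function that is a very strict subsolution wherever $\kappa_n$ is very negative (Section 5).

## 2. Preliminaries

In Sections 2–6, the constants $c,C>0$ and those in $O(\cdot)$ depend only on the data of Theorem A, unless stated otherwise. Put $\theta=0$ if $\psi$ is independent of $\nu$. Otherwise put $\theta=1$; in that case (E) holds.

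At a given point, $E_1,\dots,E_n$ is an orthonormal principal basis. We write

$$T=\sum f_i,\qquad H=\sum f_i\kappa_i,\qquad S=\sum f_i\kappa_i^2,\qquad |\xi|_f^2=\sum f_i\xi_i^2 .$$

We use the following standard facts ([CNS1]; see also [ABL, Section 2]). The symmetric matrices with eigenvalues in $\Gamma$ form a convex set, and $F(A)=f(\kappa(A))$ is concave on it. Also $f_1\le\dots\le f_n$, and at a diagonal matrix

$$F''(\eta,\eta)=\sum f_{ij}\eta_{ii}\eta_{jj}+\sum_{i\ne j}\frac{f_i-f_j}{\kappa_i-\kappa_j}\eta_{ij}^2. \tag{2.1}$$

By (F), $\Gamma\neq\mathbb R^n$. Hence $\sum\kappa_i>0$ on $\Gamma$, and $|\kappa_i|\le(n-1)\kappa_1$. Let $m\geq 1$ be the least integer such that $(1,\dots,1,0,\dots,0)$, with $m$ ones, lies in $\Gamma$. The next lemma is known; for part (iii), compare [Yu].

**Lemma 2.1.**

(i) *On $\Sigma$ we have $0\le H\le\psi$ and $T\ge c$. Also, $f(t\xi)\to\infty$ as $t\to\infty$, locally uniformly in $\xi\in\Gamma$.*

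(ii) *If $\xi\in\bar\Gamma$ and $\xi_1\ge\dots\ge\xi_n$, then $\xi_m+\dots+\xi_n\ge0$.*

(iii) *If $\kappa_i<0$, then $f_i\ge cT$.*

*Proof.* For $\xi\in\bar\Gamma$ and $t>0$ we have $0<f(\kappa+t\xi)\le f(\kappa)+t\sum f_i\xi_i$. Hence

$$\sum f_i\xi_i\ge0\qquad(\xi\in\bar\Gamma). \tag{2.2}$$

In particular $H\ge0$. Letting $t\to0$ in $0<f(t\kappa)\le f(\kappa)+(t-1)H$ gives $H\le \psi$.

Write $\mathbf 1=(1,\dots,1)$. By monotonicity, $f(t\mathbf 1)\to\infty$. Since $f(t\mathbf 1)\le f(\kappa)+tT$, we get $T\ge c$. If $\xi-\varepsilon\mathbf 1\in\Gamma$, then (2.2) gives $f(t\xi)\ge f(t\varepsilon\mathbf 1)$. This proves (i).

Suppose (ii) fails. Average the last $n-m+1$ entries and increase the others. This gives $(R,\dots,R,-\varepsilon,\dots,-\varepsilon)\in\bar\Gamma$, with $m-1$ entries $R>0$. Adding $\varepsilon\mathbf 1$ contradicts the minimality of $m$.

Since $\Gamma$ is open, it contains some $(1,\dots,1,-\varepsilon,\dots,-\varepsilon)$ with $m$ ones. By (2.2), $mf_m\ge\varepsilon\sum_{i>m}f_i$, so $f_m\ge cT$. By (ii), $\kappa_i<0$ implies $i>m$. This proves (iii). ∎

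Since $T\ge c$, bounded terms are $O(T)$.

### The linearized operator

Let $\psi_x$ be the horizontal differential of $\psi$, and let $b\in\nu^\perp=T\Sigma$ be its gradient in $\nu$. Define

$$\mathcal Lw=\sum f_i\nabla_{ii}w-\nabla_bw .$$

We also apply $\mathcal L$ to ambient vector fields along $\Sigma$, using $\bar\nabla$. Our convention is $\bar R(X,Y)=[\bar\nabla_X,\bar\nabla_Y]-\bar\nabla_{[X,Y]}$.

We have $\bar\nabla_{ii}\nu=(\nabla_iA)E_i-\kappa_i^2\nu$. The Codazzi equation reads $(\nabla_XA)Y-(\nabla_YA)X=\bar R(X,Y)\nu$. Differentiating (1.1) gives $\sum_i f_i\nabla_jA_{ii}=\psi_x(E_j)+\kappa_jb_j$. Therefore, for any vector $W$ with tangential part $W^\top$,

$$\langle\mathcal L\nu,W\rangle=-S\langle\nu,W\rangle+\psi_x(W^\top)-\sum f_i\langle\bar R(E_i,W^\top)E_i,\nu\rangle. \tag{2.3}$$

Put $\tau=\langle V,\nu\rangle$. Then $\mathcal L\tau=-\tau S+O(T+\sum f_i|\kappa_i|)$, and $\sum f_i|\kappa_i|\le\sqrt{ST}$. Also $\mathcal L\Phi=\sum f_i\bar\nabla^2\Phi(E_i,E_i)-H\,d\Phi(\nu)-d\Phi(b)$. Hence, for some $c_0>0$,

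$$|\nabla\tau|\le C(1+|A|),\qquad \mathcal L\tau\le-\tfrac{\tau_0}2S+C_0T,\qquad \mathcal L\Phi\ge c_0T-C_0(H+\theta). \tag{2.4}$$

### Nearby points

Take ambient normal coordinates at $x\in\Sigma$, with last axis along $V(x)$. In a ball of fixed size, $\Sigma$ is uniformly transverse to this axis. Since $\Sigma$ is closed, radial segments in the horizontal plane lift to $\Sigma$. So the sheet through $x$ is a graph with bounded gradient over a ball of fixed size, and $\nu$ is its upward normal.

Fix a small $r_0$ so that this graph contains $\{y:d_\Sigma(x,y)\le r_0\}$. For such $y$, put

$$z=z(x,y)=\overline{\exp}_x^{\,-1}(y),\qquad r=|z|.$$

Then $r\le d_\Sigma(x,y)\le Cr$. We identify $T_y\bar M$ with $T_x\bar M$ by parallel transport along the short ambient geodesic. This agrees with the coordinate identification up to $O(r^2)$. We write $\nu=\nu(x)$ and $\nu_y=\nu(y)$.

A *coupling* is a linear isometry $P:T_x\Sigma\to T_y\Sigma$. For $x'$ near $x$, it defines a point $y(x')=\exp^\Sigma_y\big(P(\exp_x^\Sigma)^{-1}x'\big)$, and hence a vector field $z(x',y(x'))$ along $\Sigma$. Put $\xi_i=PE_i-E_i$.

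**Lemma 2.2.** *Let $\alpha=|\nu_y-\nu|$ and $B=1+|A(x)|+|A(y)|$. At $x$, this vector field satisfies*

$$\bar\nabla_iz=\xi_i+O(r^2),\qquad |\mathcal Lz|\le CBT,$$

*and*

$$\begin{aligned}-\langle\mathcal Lz,\nu_y\rangle-\langle z,\mathcal L\nu\rangle\ \ge\ &\tfrac12\alpha^2H+\langle z,\nu\rangle S-C\theta\alpha^2\\&-C\big(Br^2+\alpha r+|\langle z,\nu\rangle|\big)T-Cr\sum f_i|\xi_i|.\end{aligned} \tag{2.5}$$

*If instead $y$ is held fixed, then $\bar\nabla_iz=-E_i+O(r^2)$.*

*Proof.* Let $x(t),y(t)$ be curves with initial velocities $X,Y$ of length at most $1$. Let $\gamma(u,t)$, $0\le u\le1$, be the geodesics joining them. Put $J=\partial_t\gamma$ and $J_2=\bar\nabla_tJ$, and let primes denote $\bar\nabla_u$.

The Jacobi equation $J''=\bar R(\gamma',J)\gamma'$, with $|\gamma'|=r$, gives $J'=Y-X+O(r^2)$. Differentiating it in $t$ and commuting derivatives gives

$$J_2''=\bar R(\gamma',J_2)\gamma'+O(r^2+r|J'|).$$

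The boundary values of $J_2$ are the covariant accelerations $\ddot x,\ddot y$. Moreover $\dot z=J'(0)$ and $\ddot z=J_2'(0)+\bar R(X,z)X$. Thus $\dot z=Y-X+O(r^2)$, and

$$\ddot z=\ddot y-\ddot x+\bar R(X,z)X+O\big(r|Y-X|+r^2(1+|\ddot x|+|\ddot y|)\big).$$

Apply this to the geodesics of $\Sigma$ with velocities $E_i$ and $PE_i$. Put $H^*=\sum f_iA_y(PE_i,PE_i)$, with $f_i$ evaluated at $x$. Then

$$\mathcal Lz=-H^*\nu_y+H\nu+\sum f_i\bar R(E_i,z)E_i-\sum b_i\xi_i+O\Big(r\sum f_i|\xi_i|+Br^2T\Big).$$

By concavity of $F$ and Taylor's formula,

$$H^*-H\ge\psi(y,\nu_y)-\psi(x,\nu)=\psi_x(z)+\langle b,\nu_y\rangle+O(r^2+\alpha r+\theta\alpha^2).$$

Also $\sum b_i\langle\xi_i,\nu_y\rangle=-\langle b,\nu_y\rangle$ and $1-\langle\nu,\nu_y\rangle=\alpha^2/2$.

Combine these with (2.3) for $W=z$. The terms containing $b$ cancel. The terms containing $\psi_x$ or $\bar R$ cancel up to $O((\alpha r+|\langle z,\nu\rangle|)T)$. This gives (2.5). ∎

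## 3. The inscribed ball curvature

Define

$$q(x,y)=-\frac{2\langle z,\nu\rangle}{|z|^2},\qquad \mu(x)=\sup_{0<d_\Sigma(x,y)\le r_0}q(x,y),\qquad \Lambda=\max_\Sigma\mu .$$

Let $\gamma$ be a unit speed geodesic of $\Sigma$ from $x$, with initial velocity $E$. In normal coordinates,

$$z(x,\gamma(t))=tE+\tfrac{t^2}{2}\bar\nabla_t\dot\gamma(0)+\tfrac{t^3}{6}\bar\nabla_t^2\dot\gamma(0)+O(t^4).$$

Hence

$$q(x,\gamma(t))=A(E,E)+\tfrac t3(\nabla_EA)(E,E)+O(t^2). \tag{3.1}$$

In these two expansions the remainders may depend on $\Sigma$.

It follows that $\mu$ is finite and upper semicontinuous, and that $\mu\ge\kappa_1>0$. At each $x$, either $\mu=\kappa_1$ or the supremum is attained at some $y\ne x$. Since $|A|\le C\mu$, Theorem A follows from a bound on $\Lambda$.

**Proposition 3.1.** *There is a constant $C_1\geq1$ with the following property. Let $\phi$ be smooth near $x$, with $\phi\ge\log\mu$ and equality at $x$. Suppose that $\mu(x)\ge C_1$, and that $|\nabla\phi(x)|\le K\mu(x)$ for some $K\ge1$. Then, at $x$,*

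$$\mathcal L\phi\ge-C_1K^2\mu^2T. \tag{3.2}$$

*If also $\kappa_n\ge-\mu/2$, then*

$$\mathcal L\phi\ge\mu(H+\theta)-C_1S-C_1KT. \tag{3.3}$$

It is essential that the coefficient of $S$ in (3.3) does not depend on $K$.

*Proof.* **Case 1: $\mu(x)=\kappa_1(x)$.** Let $l$ be the multiplicity of $\kappa_1$, and put $g=e^\phi$. The tensor $g\,\mathrm{Id}-A$ is nonnegative near $x$. Its first and second variations along geodesics give, as in [BCD, Lemma 5],

$$\nabla_iA_{jj'}=g_i\delta_{jj'}\quad(j,j'\le l),\qquad g_{ii}\ge\nabla_{ii}A_{11}+2\sum_{j>l}\frac{(\nabla_iA_{1j})^2}{\kappa_1-\kappa_j}.$$

Since $q(x,\cdot)\le\kappa_1$, using (3.1) with both signs of $t$ gives $\nabla_jA_{jj}=0$ for $j\le l$. Hence

$$\phi_j=0\qquad(j\le l). \tag{3.4}$$

The commutation formula gives

$$\nabla_{ii}A_{11}=\nabla_{11}A_{ii}+\kappa_1^2\kappa_i-\kappa_1\kappa_i^2+O(\mu),$$

and Codazzi gives $\nabla_1A_{1j}=g_j+O(1)$. Differentiating (1.1) twice and using (2.1), we obtain

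$$\sum f_i\nabla_{11}A_{ii}\ge\langle b,\nabla g\rangle-C\mu-C\theta\mu^2+2\sum_{j>l}\frac{f_j-f_1}{\kappa_1-\kappa_j}(\nabla_1A_{1j})^2 .$$

Combining these facts with (3.4) yields

$$\mathcal L\phi\ge\mu H-S-CT-C\theta\mu+\sum_{j>l}f_j\Big[\frac{2\mu}{\mu-\kappa_j}\big(\phi_j+O(\mu^{-1})\big)^2-\phi_j^2\Big].$$

This implies (3.2).

If $\kappa_n\ge-\mu/2$, then $2\mu/(\mu-\kappa_j)\ge4/3$, so each bracket is at least $-C$. When $\theta=1$, condition (E) gives

$$f_1\ge\frac c{1+\kappa_1},\qquad S+T\ge f_1(1+\kappa_1^2)\ge c(1+\kappa_1). \tag{3.5}$$

Thus $\theta\mu\le C(S+T)$, and (3.3) follows.

**Case 2: $\mu(x)=q(x,y)$ with $y\ne x$.** Put

$$e=z/r,\qquad e_i=\langle e,E_i\rangle,\qquad s=-\langle e,\nu\rangle=\frac{\mu r}2,\qquad \gamma_i=1-\frac{\kappa_i}\mu\in[0,n].$$

Then $r\le2/\mu$, so $d_\Sigma(x,y)<r_0$.

*Geometry of the contact.* In normal coordinates at $x$, consider the open Euclidean ball with centre $-\nu/\mu$ and radius $1/\mu$. It misses the local graph, lies below it, and touches it at $x$ and $y$. So the upward Euclidean normal at $y$ is

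$$\hat\nu=\nu+\mu z=R_e\nu,$$

where $R_e$ denotes reflection in $e^\perp$. Consequently $\nu_y=\hat\nu+O(r^2)$ and $\alpha=\mu r+O(r^2)$.

Comparison with the ball gives $\kappa_1(y)\le C\mu$, so $B\le C\mu$. Both $\nu$ and $\hat\nu$ have last component at least $c$, so

$$\sum e_i^2=1-s^2=\tfrac14|\nu+\hat\nu|^2\ge c. \tag{3.6}$$

*First variation.* The two-point function

$$D=-\langle z,\nu\rangle-\tfrac12\exp(\phi)|z|^2,$$

with $\nu$ and $\phi$ evaluated at the first point, has a local maximum $0$ at $(x,y)$. Differentiating with $y$ fixed gives

$$\phi_i=\frac{2\gamma_ie_i}{r}+O(\mu^{-1}),\qquad\text{and hence}\qquad \gamma_i|e_i|\le CKs. \tag{3.7}$$

*Second variation.* Let $P:\nu^\perp\to\hat\nu^\perp$ be any linear isometry, and put $\xi_i=PE_i-E_i$. A rotation of size $O(r^2)$ turns $P$ into a coupling, so Lemma 2.2 holds with these $\xi_i$. Along this coupling, writing $z_i=\bar\nabla_iz$, we have

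$$\begin{aligned}0\ge\mathcal LD={}&-\langle\mathcal Lz,\hat\nu\rangle-\langle z,\mathcal L\nu\rangle-\tfrac12\mu r^2\big(\mathcal L\phi+|\nabla\phi|_f^2\big)\\&-\sum f_i\big[2\kappa_i\langle z_i,E_i\rangle+\mu|z_i|^2+2\mu\phi_i\langle z,z_i\rangle\big].\end{aligned}$$

Replacing $\hat\nu$ by $\nu_y$, and $z_i$ by $\xi_i$, costs $O(\mu r^2T)$. Also $2\langle\xi_i,E_i\rangle=-|\xi_i|^2$. Divide by $\mu r^2/2=sr$, and use (2.5) and (3.7). This gives

$$\mathcal L\phi\ge\mu H-S-C\theta\mu-CKT+\sum f_i\Big(\frac{Q_i}{r^2}-\frac{C|\xi_i|}{s}\Big), \tag{3.8}$$

where

$$Q_i=-4\gamma_i^2e_i^2-8\gamma_ie_i\langle e,\xi_i\rangle-2\gamma_i|\xi_i|^2 .$$

We use two choices of $P$.

*First choice: $P=R_e$.* Then $\xi_i=-2e_ie$, and $Q_i$ equals

$$Q_i'=4\gamma_i(2-\gamma_i)e_i^2 .$$

Here the error $|\xi_i|/s$, which comes from the ambient curvature, may be large when $s$ is small. The second choice corrects this.

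*Second choice.* Suppose $Ks\le c_1$, where $c_1$ is a small constant. Put $w=\sum(1-\gamma_i/2)e_iE_i$. By (3.7), $|e-w|\le CKs\le1/2$. Let

$$v=w/|w|,\qquad d=e-\langle e,v\rangle v,\qquad P=R_eR_v .$$

Since $v\perp\nu$, the map $P$ sends $\nu^\perp$ to $\hat\nu^\perp$. Direct calculation gives

$$\langle e,\xi_i\rangle=-2d_i,\qquad |\xi_i|^2=4d_i^2+4v_i^2|d|^2 .$$

We have $|d|\le|e-w|\le CKs$ and $|v_i|\le C|e_i|$. Moreover $\langle e,v\rangle v=(1+O(Ks))w$, so $d_i=e_i(\gamma_i/2+O(Ks))$. Therefore $|\xi_i|\le CKs$, and $Q_i$ equals a number $Q_i''$ with

$$\big|Q_i''-2\gamma_i^2(2-\gamma_i)e_i^2\big|\le C_*Ks\,\gamma_ie_i^2 .$$

Decrease $c_1$ so that $2C_*c_1\le1$.

*Averaging.* If $Ks>c_1$, use (3.8) with the first choice only. If $Ks\le c_1$, average the two versions of (3.8), giving weight $t=2C_*Ks$ to the first and $1-t$ to the second. In either case the averaged value of $|\xi_i|/s$ is at most $CK$. By (3.7), the averaged value $\bar Q_i$ of $Q_i$ is at least $-CK^2s^2$. This proves (3.2).

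Now suppose $\kappa_n\ge-\mu/2$, so that $\gamma_i\le3/2$ for all $i$. Then

$$Q_i'\ge(\gamma_i^2+\gamma_i/2)e_i^2,\qquad Q_i''\ge(\gamma_i^2-t\gamma_i/2)e_i^2 .$$

Hence $\bar Q_i\ge\gamma_i^2e_i^2$, and

$$\mathcal L\phi\ge\mu H-S-C_2\theta\mu-CKT+r^{-2}\sum f_i\gamma_i^2e_i^2 .$$

If $\theta=0$, this gives (3.3).

Let $\theta=1$, and let $\varepsilon\in(0,1/2]$. If $1+\kappa_1\le\varepsilon\mu$, then all $\gamma_i\ge1/2$. By (3.5), (3.6) and $r\le2/\mu$, the last term is then at least $c\mu/\varepsilon$. Fix $\varepsilon$ so that $c/\varepsilon\ge C_2+1$. If instead $1+\kappa_1>\varepsilon\mu$, then (3.5) gives $\mu\le C(S+T)$. In both cases (3.3) follows. ∎

## 4. Blow-up limits are convex

**Proposition 4.1.** *For each $\varepsilon>0$ the following holds if $\Lambda$ is large enough, depending on $\varepsilon$ and the data:*

$$\langle z,\nu_y-\nu\rangle\ge-\varepsilon/\Lambda\qquad\text{whenever }d_\Sigma(x,y)\le1/\Lambda .$$

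*Proof.* Suppose this fails at points $x_j,y_j$ of solutions $\Sigma_j$ with $\Lambda_j\to\infty$. The functions $\psi_j$ may vary, with uniform bounds.

Dilate the normal coordinates at $x_j$ by $\Lambda_j$. The rescaled metrics converge smoothly on compact sets to the Euclidean metric. The local sheets, still denoted $\Sigma_j$, are graphs $X_{n+1}=-v_j(X')$ over balls exhausting $\mathbb R^n$. They satisfy $v_j(0)=0$ and have uniformly bounded first and second derivatives.

Along a subsequence, $v_j\to v$ in $C^1_{\rm loc}$, where $v$ is Lipschitz and $C^{1,1}$. The limit graph $\Sigma_\infty$ has normal $(Dv,1)/\sqrt{1+|Dv|^2}$. It suffices to show that $v$ is convex, since then $\langle y-x,\nu(y)-\nu(x)\rangle\ge0$ on $\Sigma_\infty$.

**Step 1.** *For every unit vector $\omega\in\mathbb R^n$,*

$$\lim_{R\to\infty}\frac{v(R\omega)}R=\ell(\omega):=\sup_{\mathbb R^n}Dv\cdot\omega. \tag{4.1}$$

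Clearly $v(R\omega)\le R\ell(\omega)$. Let $a$ be the unit vector in the direction $(-\omega,\ell(\omega))$. Then

$$\inf_{\Sigma_\infty}\langle a,\nu\rangle=0. \tag{4.2}$$

Suppose (4.1) fails. Since $v$ is Lipschitz, there is $\eta\in(0,1)$ such that $\operatorname{dist}(-Ra,\Sigma_\infty)\ge2\eta R$ for arbitrarily large $R$. We contradict (4.2) by Korevaar's method.

Fix $X_0\in\Sigma_\infty$, and choose such an $R$ with $\eta R>|X_0|$. Translate $X_0$ to the origin and dilate by $1/R$. The closed ball $\bar B(-a,\eta)$ now misses $\Sigma_\infty$. Let $X^\perp$ be the component of $X$ orthogonal to $a$, and set

$$\varphi=1-X\cdot a-2\eta^{-2}|X^\perp|^2,\qquad \mathcal D=\{\varphi\ge0,\ X\cdot a\ge-1\}.$$

The set $\mathcal D$ is compact, and $\varphi\le2$ on it. Its flat face lies in $\bar B(-a,\eta)$, so it misses $\Sigma_j$ for large $j$.

For small $\delta>0$, let $a^\delta=a+\delta\,\partial_{n+1}$. On $\Sigma_j$, in the rescaled metric, put

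$$w=\langle a^\delta,\nu\rangle,\qquad a_i=\langle a^\delta,E_i\rangle,\qquad L'=T^{-1}\sum f_i\nabla_{ii}.$$

The coefficients $f_i$ are those of the unscaled equation. Let $\kappa_i'$ be the rescaled curvatures. Below, $o(1)$ refers to $j\to\infty$ with all other parameters fixed.

For large $j$ we have $w\ge c\delta$ on $\Sigma_j\cap\mathcal D$. Lemma 2.1(i) gives $T^{-1}\sum f_i\kappa_i'=o(1)$. Rescaling (2.3) gives $L'\nu=-(T^{-1}\sum f_i\kappa_i'^2)\nu+o(1)$. The covariant derivatives of $a^\delta$ are $o(1)$. Hence

$$w_i=\kappa_i'a_i+o(1),\qquad L'w\le o(1),\qquad L'\varphi\ge-C_\eta,$$

where $C_\eta$ does not depend on $R$, $X_0$ or $\delta$.

For $\lambda\ge1$, the function $(e^{\lambda\varphi}-1)/w$ on $\Sigma_j\cap\mathcal D$ has a positive interior maximum $Q_j\le e^{2\lambda}/(c\delta)$. At the maximum point,

$$\lambda e^{\lambda\varphi}\varphi_i=Q_j\kappa_i'a_i+o(1),\qquad \lambda T^{-1}\sum f_i\varphi_i^2\le C_\eta+o(1). \tag{4.3}$$

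Suppose $w\le w_0$ at that point, where $w_0$ and $\delta$ are small in terms of $\eta$. Then

$$\sum\varphi_ia_i=d\varphi(a^\delta)-w\,d\varphi(\nu)\le-\tfrac12 .$$

So some index $i$ has $\varphi_ia_i\le-1/(2n)$, and thus $|\varphi_i|\ge1/(4n)$. For large $j$, the first relation in (4.3) forces $\kappa_i'<0$. By Lemma 2.1(iii), $f_i\ge cT$. This contradicts the second relation once $\lambda$ is fixed large in terms of $\eta$.

Therefore $Q_j\le e^{2\lambda}/w_0$. Evaluate at points tending to the origin, where $\varphi=1$. Letting $j\to\infty$ and then $\delta\to0$ gives

$$\langle a,\nu(X_0)\rangle\ge w_0e^{-2\lambda}(e^\lambda-1).$$

This bound is independent of $X_0$, which contradicts (4.2).

**Step 2.** Let $p_0$ be a relative interior point of the closed convex hull of $Dv(\mathbb R^n)$. Let $E$ be the span of $Dv(\mathbb R^n)-p_0$. *We claim that $\dim E\le m-1$.*

Suppose $\dim E\ge m$. The function $v(X)-p_0\cdot X$ on $\mathbb R^n$ is invariant under translations by $E^\perp$. The convergence in (4.1) is uniform in $\omega$, because $v$ is Lipschitz. Also $\ell(\omega)-p_0\cdot\omega$ has a positive lower bound on the unit sphere of $E$. So we can choose $R$ with $v-p_0\cdot X\ge2$ on $\{|X_E|=R\}$. Put

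$$p_\delta(X)=p_0\cdot X+R^{-2}|X_E|^2-\delta|X_{E^\perp}|^2,\qquad \mathcal C=\{|X_E|\le R,\ |X_{E^\perp}|\le1\}.$$

For $\delta>0$, the minimum of $v-p_\delta$ on $\mathcal C$ is strictly smaller than its minimum on $\partial\mathcal C$. Hence $v_j-p_\delta$ has an interior minimum for large $j$.

When $\delta=0$, the graph of $-p_\delta$ has nonnegative Euclidean curvatures, at least $m$ of them positive. So its curvature vectors lie in $\Gamma$. Fix $\delta>0$ small. For large $j$, the curvature vectors over $\mathcal C$ of bounded vertical translates of this graph, in the rescaled metrics, lie in a fixed compact subset of $\Gamma$.

At the interior minimum, the rescaled curvatures of $\Sigma_j$ dominate such a vector $\xi_j$. Thus $\psi_j\ge f(\Lambda_j\xi_j)\to\infty$ by Lemma 2.1(i). This is a contradiction.

**Step 3.** We have $D^2v_j\rightharpoonup D^2v$ weakly-$*$, and $Dv_j\to Dv$ locally uniformly. So the second fundamental forms, written in the Gram–Schmidt frames of the graph coordinates, converge weakly-$*$. The matrices with eigenvalues in $\bar\Gamma$ form a closed convex set. Hence the curvature vector of $\Sigma_\infty$ lies in $\bar\Gamma$ almost everywhere.

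By Step 2, at least $n-m+1$ of these curvatures vanish. By Lemma 2.1(ii), none is negative. So $D^2v\ge0$ almost everywhere, and $v$ is convex. ∎

## 5. A small function that detects negative curvature

Proposition 4.1 gives no pointwise bound on $\kappa_n$. The next proposition converts it into a form that the maximum principle can use. A *lower support* for $U$ at $x$ is a smooth function $\tilde U\le U$ near $x$, with equality at $x$.

**Proposition 5.1.** *Let $\varepsilon\in(0,1)$. If $\Lambda$ is large enough, depending on $\varepsilon$ and the data, there is a continuous $U:\Sigma\to[0,\varepsilon]$ with the following property. At every $x$, it has a lower support $\tilde U$ that satisfies, at $x$,*

$$|\nabla\tilde U|\le\varepsilon\Lambda,\qquad \mathcal L\tilde U\ge\frac{\kappa_n^2T}{16n}\,\mathbf 1_{\{\kappa_n\le-\varepsilon\Lambda\}}-\varepsilon(S+T+\theta\Lambda).$$

*Proof.* Assume $\Lambda\ge1$. Since $|A|\le C\Lambda$, for $d_\Sigma(x,y)\le r_0$ we have

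$$|\nu_y-\nu|\le C\Lambda r,\qquad |\langle z,\nu\rangle|\le C\Lambda r^2. \tag{5.1}$$

Let $\varepsilon_1\le1/4$ be a small multiple of $\varepsilon$, to be fixed below. Choose a finite family of smooth ambient vector fields $Y$, with $|Y|\le2$, such that every unit vector over $\Omega$ is within $\varepsilon_1$ of the value of one of them.

Constants $C'$ may depend on this family, but not on $\delta$ or $\Lambda$. Let $\delta>0$ be small, and put $\rho=\delta/\Lambda$.

**Construction.** For each $Y$ in the family, put $W=Y^\top$ and $\zeta=z/\rho$, and define

$$G(x,y)=-\langle\zeta,\nu\rangle-\tfrac12|\zeta-W(x)|^2,\qquad Z(x)=\max_{d_\Sigma(x,y)\le r_0}G(x,y).$$

Testing with $y=\exp_x^\Sigma(\rho W)$ gives $Z\ge-C\delta$. By (5.1), $|\langle\zeta,\nu\rangle|\le C\delta|\zeta|^2$. So for small $\delta$, every maximizer $y$ satisfies

$$|\zeta|\le3,\qquad |\zeta-W|\le C\sqrt\delta,\qquad |\nu_y-\nu|\le C\delta,\qquad |Z|\le C_3\delta. \tag{5.2}$$

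In particular, maximizers are interior, and $Z$ is continuous.

Fix $x$ and a maximizer $y$, possibly $y=x$. The first-order condition in $y$ says that $\nu+\zeta-W$ is a Euclidean normal to $\Sigma$ at $y$, in normal coordinates at $x$. Therefore

$$\mathbf n:=\nu+\zeta-W=\lambda\nu_y+O(\rho^2),\qquad \lambda=1+O(\sqrt\delta). \tag{5.3}$$

Use the coupling given by reflection in $(\nu+\nu_y)^\perp$. For it,

$$\xi_i=-\frac{\rho\beta_i}{1+\langle\nu,\nu_y\rangle}(\nu+\nu_y),\qquad \beta_i:=\rho^{-1}\langle E_i,\nu_y\rangle=O(\Lambda).$$

The function $\tilde Z(x')=G(x',y(x'))$ is a lower support for $Z$ at $x$.

**First derivatives.** We have $|\bar\nabla_iW|\le C'(1+|\kappa_i|)$, and

$$\tilde Z_i=-\langle\bar\nabla_i\zeta,\mathbf n\rangle-\kappa_i\langle\zeta,E_i\rangle+\langle\zeta-W,\bar\nabla_iW\rangle .$$

By Lemma 2.2, (5.2) and (5.3),

$$\big|\tilde Z_i-\lambda\beta_i+\kappa_i\langle\zeta,E_i\rangle\big|\le C'\sqrt\delta\,(1+|\kappa_i|). \tag{5.4}$$

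It follows that $|\nabla\tilde Z|\le C'\Lambda$, and that

$$|\bar\nabla_i\zeta|\le C(1+|\beta_i|)\le C'(1+|\kappa_i|+|\tilde Z_i|). \tag{5.5}$$

**Second derivatives.** We compute

$$\begin{aligned}\mathcal L\tilde Z={}&-\langle\mathcal L\zeta,\mathbf n\rangle-\langle\zeta,\mathcal L\nu\rangle+\langle\zeta-W,\mathcal LW\rangle\\&-\sum f_i\big[2\kappa_i\langle\bar\nabla_i\zeta,E_i\rangle+|\bar\nabla_i\zeta-\bar\nabla_iW|^2\big].\end{aligned}$$

By (2.3), $|\mathcal L\nu|+|\mathcal LW|\le C'(S+T)$. Apply Lemma 2.2 with $r\le3\rho$, $\alpha\le C\delta$ and $B\le C\Lambda$. Together with (5.3), it gives

$$-\langle\mathcal Lz,\mathbf n\rangle\ge-C\theta\delta^2-C\rho(S+T).$$

Using (5.5), we conclude that

$$\mathcal L\tilde Z\ge-C'\big(S+T+\theta\Lambda+|\nabla\tilde Z|_f^2\big). \tag{5.6}$$

Now sum over the family and set

$$U=\sum_Y(Z+2C_3\delta)^2,\qquad \tilde U=\sum_Y(\tilde Z+2C_3\delta)^2 .$$

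Since $C_3\delta\le Z+2C_3\delta\le3C_3\delta$, the function $\tilde U$ is a lower support for $U$. We have $0\le U\le C'\delta^2$ and $|\nabla\tilde U|\le C'\delta\Lambda$. By (5.6), for small $\delta$,

$$\mathcal L\tilde U\ge\sum_Y|\nabla\tilde Z|_f^2-C'\delta(S+T+\theta\Lambda). \tag{5.7}$$

**Negative curvature.** Suppose $\kappa_n(x)\le-\varepsilon\Lambda$. Choose $Y$ with $|Y(x)-E_n|\le\varepsilon_1$. For small $\delta$ we have $|\zeta-E_n|\le2\varepsilon_1$ and $d_\Sigma(x,y)\le1/\Lambda$.

Apply Proposition 4.1 with $\delta^3$ in place of $\varepsilon$. For large $\Lambda$,

$$\beta_n=\rho^{-2}\langle z,\nu_y-\nu\rangle+\rho^{-1}\langle E_n-\zeta,\nu_y-\nu\rangle\ge-(\delta+C\varepsilon_1)\Lambda .$$

By (5.4),

$$\tilde Z_n\ge\tfrac12|\kappa_n|-(C\varepsilon_1+C'\sqrt\delta)\Lambda ,$$

where $C$ does not depend on the family.

First fix $\varepsilon_1$ with $C\varepsilon_1\le\varepsilon/8$, and then fix the family. Next choose $\delta$ so small that $C'\sqrt\delta\le\varepsilon/8$ and all earlier requirements hold. Finally take $\Lambda$ large. Then $\tilde Z_n\ge|\kappa_n|/4$. Since $f_n\ge T/n$, the proposition follows from (5.7). ∎

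## 6. Proof of Theorem A

Choose, in this order,

$$N_1=\frac{2(C_1+1)}{\tau_0},\qquad K=C_4(N_1+1),\qquad N_2=\frac{C_0N_1+C_1K+2}{c_0},\qquad N_3=64n(C_1K^2+1).$$

Here $C_4\ge1$ depends only on the data and is specified below. Put

$$\eta=\exp\big(-N_1\max_\Omega|V|-N_2\operatorname{osc}_\Omega\Phi-1\big),\qquad \varepsilon=\frac{\eta}{2N_3}.$$

Suppose $\Lambda$ is large in terms of all these constants, and let $U$ be given by Proposition 5.1. Let $x$ be a maximum point of

$$\log\mu-N_1\tau+N_2\Phi+N_3U .$$

Then $\mu(x)\ge\eta\Lambda$, so $\mu(x)$ is large too. For a suitable additive constant,

$$\phi=N_1\tau-N_2\Phi-N_3\tilde U+\text{const}$$

satisfies $\phi\ge\log\mu$ near $x$, with equality at $x$.

At $x$ we have $N_3\varepsilon\Lambda\le\mu/2$. Once $\mu\ge\max(1,N_2)$, it follows that $|\nabla\phi|\le C(N_1+1)\mu$. Take $C_4$ to be at least this constant $C$. Then Proposition 3.1 applies with our $K$.

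We may also assume $C_0N_2\le\mu/2$. Then (2.4) and Proposition 5.1 give

$$\mathcal L\phi\le\mu(H+\theta)-C_1S-(C_1K+1)T-\frac{N_3}{16n}\kappa_n^2T\,\mathbf 1_{\{\kappa_n\le-\varepsilon\Lambda\}}. \tag{6.1}$$

If $\kappa_n\ge-\mu/2$, then (3.3) and (6.1) give $T\le0$, which is false.

If $\kappa_n<-\mu/2$, then $\kappa_n\le-\varepsilon\Lambda$. Now (3.2) and (6.1) give

$$\mu^2T\le\mu(H+\theta)\le C\mu .$$

Since $T\ge c$, this is false for large $\mu$.

So $\Lambda$ is bounded in terms of the data, and so is $|A|$. ∎

## 7. Proof of Theorem B

Take $\Omega=[t_-,t_+]\times M$, $V=h\partial_t$ and $\Phi=\int h\,dt$. Then $\bar\nabla\Phi=V$ and $\bar\nabla V=h'\,\mathrm{Id}$, so $\Phi$ is strictly convex on $\Omega$. The remaining argument follows the scheme of [CNS2, ABL, CLW].

**Gradient estimate.** Let a graph in $\Omega$ solve (1.1). Then $\tau>0$ and $\nabla\tau=AV^\top$. By (2.3),

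$$\mathcal L\tau=h'H-\tau S+\psi_x(V^\top)-\sum f_i\langle\bar R(E_i,V^\top)E_i,\nu\rangle .$$

From $\bar\nabla V=h'\,\mathrm{Id}$ we get

$$\bar R(X,Y)V=\frac{h''}h\big(\langle X,V\rangle Y-\langle Y,V\rangle X\big).$$

Since $V^\top=V-\tau\nu$, the curvature term in $\mathcal L\tau$ is $O(\tau T)$.

The vector $\nu$ is within $C\tau$ of a unit vector orthogonal to $\partial_t$. So hypothesis 3 and $H\le\psi$ give

$$h'H+\psi_x(V)\le\partial_t(h\psi)\le C\tau .$$

Hence $\mathcal L\tau\le C\tau T$. Also $\mathcal L\Phi\le CT$.

Let $\beta\ge1$. At a minimum of $\log\tau+\beta\Phi$ we have $AV^\top=-\beta\tau V^\top$. By Lemma 2.1(iii), $|V^\top|_f^2\ge cT|V^\top|^2$ there. Thus

$$0\le\mathcal L(\log\tau+\beta\Phi)\le C\beta T-c\beta^2T|V^\top|^2 .$$

For a large fixed $\beta$, this gives $|V^\top|^2\le h^2/2$, so $\tau\ge h/\sqrt2$ at the minimum point. Hence $\tau\ge\tau_0>0$ everywhere.

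**Homotopy.** Put $\psi^0(t)=f_0(t)e^{\lambda(t_0-t)}$. Choose $\lambda>0$ so large that $h\psi^0$ is decreasing on $[t_-,t_+]$. Then $\psi^0$ is decreasing as well. Since $f_0(t_+)>\bar\psi_0$, we can choose $t_0\in(t_-,t_+)$ so close to $t_+$ that $\psi^0>\bar\psi_0$ on $[t_-,t_+]$.

The functions $\psi^s=s\psi+(1-s)\psi^0$, $0\le s\le1$, satisfy hypotheses 1–3 with uniform bounds. They are independent of $\nu$ if $\psi$ is. For $s<1$, the inequalities in hypothesis 2 are strict.

The gradient estimate and Theorem A give uniform $C^2$ bounds for all solutions $u:M\to[t_-,t_+]$ of $f(\kappa)=\psi^s$. By hypothesis 1, their curvature vectors stay in a compact subset of $\Gamma$. The Evans–Krylov and Schauder estimates [GT, Chapters 6 and 17] then bound all derivatives of $u$.

At a maximum of $u$ we have $A\ge(h'/h)\mathrm{Id}$, so $\psi^s\ge f_0(u)$. At a minimum we have $\psi^s\le f_0(u)$. Consequently $t_-<u<t_+$ whenever the barrier inequalities are strict. For $s=0$, the same two inequalities force $u\equiv t_0$.

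The linearization of $f(\kappa)-\psi^0$ at this solution is $-c\Delta_M+\lambda f_0(t_0)$, with $c>0$. It is invertible.

We now use Li's degree for fully nonlinear elliptic operators on bounded open subsets of $C^{4,\alpha}(M)$ [Li]. It is invariant under homotopies with no zeros on the boundary. It equals $\pm1$ if there is a unique zero and the linearization there is invertible. If it is nonzero, a zero exists.

Apply it on the set

$$\{u:\ t_-<u<t_+,\ \|u\|_{C^{4,\alpha}}<C,\ \kappa[u]\in\Gamma'\},$$

where $C$ and the symmetric open set $\Gamma'\Subset\Gamma$ are large enough. We obtain a solution for each $s<1$. By the uniform estimates, a subsequence converges smoothly as $s\to1$ to a solution of (1.1). ∎

## 8. Examples and sharpness

*Proof of Corollary C.* Let $P$ be as in the statement, normalized to be positive on its Gårding cone $\Gamma$. By [G], $\Gamma$ is convex, $P^{1/d}$ is concave on $\Gamma$, and $P$ is hyperbolic with respect to every $\kappa\in\Gamma$. Each coordinate vector $\mathbf e_i$ lies in $\bar\Gamma$, so

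$$P(\kappa+t\mathbf e_i)=P(\kappa)\prod_j(1+t\lambda_j),\qquad\lambda_j\ge0 .$$

Since $\kappa-\sigma_1(\kappa)\mathbf e_i\notin\Gamma$, this polynomial has a root in $[-\sigma_1(\kappa),0)$. Hence

$$\partial_i\log P=\sum_j\lambda_j\ge\frac1{\sigma_1(\kappa)} .$$

This proves (F) and (E) for $P^{1/d}$, and in particular for $\sigma_k^{1/k}$.

The function $(\sigma_k/\sigma_l^\alpha)^{1/(k-\alpha l)}$ is a weighted geometric mean of the concave increasing functions $\sigma_k^{1/k}$ and $(\sigma_k/\sigma_l)^{1/(k-l)}$. The first has positive weight when $\alpha<1$. So the mean is concave and satisfies $\partial_i\log f\ge c/\sigma_1$. ∎

By [GRW], the estimate fails at $\alpha=1$. The exponent in (E) is also optimal.

**Proposition 8.1.** *For each integer $j\ge1$, there is an $f$ satisfying (F), with $f_i\ge(f/|\kappa|)^{1+1/j}$, for which the estimate of Theorem A fails in $\mathbb R^{n+1}$ with $\psi=\psi(\nu)$.*

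*Proof.* On the positive cone, let $f=(\sum\kappa_i^{-1/j})^{-j}$. This is a multiple of a concave power mean, and $f_i=(f/\kappa_i)^{1+1/j}$.

Write $\nu=(\nu',x)\in S^n$. For $0<\varepsilon\le1$, put

$$R_1(x)=(\varepsilon+x^2)^j,\qquad R_2(x)=\int_0^1\big(\varepsilon+1-t^2(1-x^2)\big)^j\,dt,$$

$$X_\varepsilon(\nu)=\Big(R_2(x)\,\nu',\ \int_0^xR_1(t)\,dt\Big).$$

With $x=\sin\vartheta$, one has $\frac d{d\vartheta}(R_2\cos\vartheta)=-R_1\sin\vartheta$. So $X_\varepsilon$ parametrizes a smooth strictly convex hypersurface of revolution by its outer normal. Its principal radii are $R_1,R_2,\dots,R_2$.

The function $R_2$ is a polynomial in $(x,\varepsilon)$, and $R_2\ge\int_0^1(1-t^2)^j\,dt>0$. The hypersurfaces are uniformly bounded, and

$$\langle X_\varepsilon,\nu\rangle=(1-x^2)R_2+x\int_0^xR_1\ge c>0 .$$

They solve (1.1) with

$$\psi_\varepsilon(\nu)=\big(\varepsilon+x^2+(n-1)R_2^{1/j}\big)^{-j}.$$

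These functions are uniformly positive, and are uniformly bounded in $C^k$ for every $k$. But $\max\kappa_1\ge\varepsilon^{-j}\to\infty$ as $\varepsilon\to0$. ∎
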